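\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\hil}{\mathcal H}
\newcommand{\ee}{\mathcal E}
\newcommand{\ff}{\mathcal F}
\newcommand{\mult}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title[Singular spectrum on one-ended trees and fractals]{Singular spectrum for Laplacians on one-ended random trees, critical clusters and fractals with dead ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

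\begin{abstract}
We study expansions in generalized eigenfunctions for real operators on stationary, finitely ramified spaces. We show that the fibers of the absolutely continuous part are never one-dimensional. It follows that every stationary Jacobi matrix on a one-ended unimodular tree has purely singular spectrum, without any assumption of independence, symmetry or disorder. The same holds on incipient infinite percolation clusters. It also holds for almost every blow-up of a p.c.f.\ self-similar dendrite other than the interval, for all regular harmonic structures and all self-similar measures.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Lenz and Teplyaev \cite{LT} decompose the Hilbert space of a selfadjoint operator $L$ into Hilbert spaces $\hil_\lambda$ of generalized eigenfunctions. Their work was prompted by the spectral analysis of infinite fractals in \cite{ST}. Once the expansion is available, the main question about a given operator is where the fibers $\hil_\lambda$ live. In particular one wants to know whether $L$ has absolutely continuous spectrum.

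On fractals the known answers rest on symmetry or on an explicit renormalization map \cite{Tep,Sab00,MT,Sab05,Qui,ST,CT}. For a general finitely ramified self-similar set, Sabot \cite{Sab04} showed that almost all blow-ups have the same spectral type. He also showed that the spectrum is pure point if compactly supported eigenfunctions account for the whole density of states. In the introduction of \cite{Sab03} he posed the problem of finding the almost sure type in the remaining cases, in the spirit of Kotani theory.

The same question arises for random graphs. Trees with infinitely many ends often carry absolutely continuous spectrum \cite{Kle,KLW}. Stationary trees with two ends are decorated lines, which is the setting of Kotani theory \cite{Kot,DS}. The case of one end includes uniform spanning trees and the local limits of critical branching processes. Here the closest result is due to Aizenman and Warzel \cite{AW}, who proved singularity of the spectrum on single-ended trees with independent, continuously distributed potentials. Other results on absence of absolutely continuous spectrum use radial symmetry \cite{BF}, or independence of the subtrees, as in the recent work of Becker and Oltman on percolation on regular trees \cite{BO}. These methods do not cover the plain Laplacian on the uniform spanning tree of $\Z^d$, or on a self-similar tree with unequal weights.

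We show that the geometry alone decides these cases. Our results are the following.
\begin{itemize}
\item Every stationary Jacobi matrix on a one-ended unimodular tree has purely singular spectrum. Among infinite unimodular trees this property characterizes those with one end.
\item The conclusion holds on every unimodular graph in which single vertices separate arbitrarily large finite sets from infinity. This includes incipient infinite clusters in every dimension in which there is no percolation at criticality.
\item The almost sure absolutely continuous spectrum is empty for every p.c.f.\ fractal with a dead end, in particular for every dendrite other than the interval.
\end{itemize}
All three come from one principle: on a stationary, finitely ramified space, a real operator has no absolutely continuous spectrum of multiplicity one. On $\Z$ this is a theorem of Deift and Simon \cite{DS}, and on strips the multiplicity is even by Kotani and Simon \cite{KS}. Their proofs use a stationary product of transfer matrices. No such product exists in our setting.

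The idea is as follows. Suppose that $\hil_\lambda$ is spanned by one real function $\psi_\lambda$, and let $T$ be a piece of the space with $n$ points and a small boundary. By stationarity, for most $x\in T$ the density $\psi_\lambda(x)^2$ is nearly constant in $\lambda$ on most intervals of length comparable to $1/n$. So only the signs of $\psi_\lambda$ can vary there. But the solutions on $T$ depend meromorphically on $\lambda$, with a bounded number of poles in such an interval, and a function of this kind cannot imitate a square wave. This is a qualitative form of Zolotarev's lower bound for rational approximation of the sign function. Hence the functions $\psi_\lambda$ are nearly parallel on $T$, which contradicts the Plancherel formula.

We do not solve Sabot's problem in full. For fractals without dead ends we exclude only multiplicity one, and we do not separate point spectrum from singular continuous spectrum.

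Section \ref{graphs} states the results for graphs. Section \ref{general} contains the deterministic inequality behind all of the results. Section \ref{fractals} treats self-similar metric measure spaces. In Section \ref{back} we return to graphs and prove the statements of Section \ref{graphs}. The appendix collects the facts on spectral densities that we use.

An operator is called real if it commutes with complex conjugation. ``Almost every $\lambda$'' refers to Lebesgue measure, and $\mult(\lambda)$ is the multiplicity of the absolutely continuous spectrum at $\lambda$. For an interval $I$ we write $3I$ for the closed concentric interval of three times the length.

\section{Jacobi matrices on unimodular graphs}\label{graphs}

Let $G$ be an infinite, connected, locally finite graph with vertex set $V$. A \textit{Jacobi matrix} on $G$ is a symmetric function $h:V\times V\to\R$ such that $h(x,y)=0$ unless $x$ and $y$ are equal or adjacent. We always assume that $h$ is essentially selfadjoint on the finitely supported functions, and we write $L$ for its closure in $\ell^2(V)$. The entries may be unbounded and may vanish. Weighted Laplacians on $\ell^2(V,m)$, with or without potential, take this form after multiplication by $\sqrt m$.

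A random triple $(G,h,o)$ with root $o\in V$, possibly carrying further marks, is \textit{unimodular} if the mass transport principle
$$\EE\sum_{x\in V}f(G,h,o,x)=\EE\sum_{x\in V}f(G,h,x,o)$$
holds for all measurable $f\geq0$ that are invariant under isomorphisms \cite{AL}. This is the meaning of ``stationary'' for graphs. Local limits of finite graphs with a uniformly chosen root are unimodular. So is the component of the identity in an invariant random subgraph of a Cayley graph, with jointly invariant coefficients $h$.

For $T\subset V$ let $\partial T$ be the set of vertices outside $T$ that have a neighbor in $T$. We call $G$ \textit{pinched} if every finite set is contained in a finite set $T$ with $|\partial T|=1$. A tree is pinched if and only if it has one end.

A unimodular triple is \textit{finitely ramified} if there are $k\in\N$ and a sequence of partitions of $V$ into finite sets, jointly unimodular with $(G,h,o)$, such that the class $T_j(o)$ of the root in the $j$-th partition satisfies
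$$|T_j(o)|\to\infty\ \text{ in probability},\qquad \PP(|\partial T_j(o)|\leq k)\to1 .$$

\begin{theorem}\label{thm-graphs}
Let $(G,h,o)$ be unimodular.
\begin{itemize}
\item[(a)] If $G$ is almost surely pinched, then $L$ almost surely has purely singular spectrum.
\item[(b)] If $(G,h,o)$ is finitely ramified, then almost surely $\mult(\lambda)\neq1$ for almost every $\lambda$.
\end{itemize}
\end{theorem}

For trees this gives a dichotomy.

\begin{coro}\label{cor-trees}
For an infinite unimodular tree $(G,o)$ the following are equivalent.
\begin{itemize}
\item[(i)] $G$ almost surely has one end.
\item[(ii)] For every random Jacobi matrix $h$ such that $(G,h,o)$ is unimodular, $L$ almost surely has purely singular spectrum.
\end{itemize}
\end{coro}

Next consider Bernoulli bond percolation $P_p$ on $\Z^d$, $d\geq2$. For $p<p_c$ let $\chi(p)$ be the expected size of the cluster of the origin, and put
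$$Q_p(\,\cdot\,)=\chi(p)^{-1}\sum_{x\in\Z^d}P_p(\,\cdot\,\cap\{0\leftrightarrow x\}).$$
By an \textit{incipient infinite cluster} we mean the cluster of the origin under a weak limit point of $Q_p$ as $p\uparrow p_c$. This construction is taken from \cite{HJ}.

\begin{coro}\label{cor-examples}
Let $(G,o)$ be one of the following rooted graphs.
\begin{itemize}
\item[(a)] The component of the identity in the wired uniform spanning forest of a Cayley graph of an infinite group that is not a finite extension of $\Z$.
\item[(b)] An incipient infinite cluster in $\Z^d$, where $d$ is such that $P_{p_c}$ has no infinite cluster.
\end{itemize}
Then $L$ almost surely has purely singular spectrum whenever $(G,h,o)$ is unimodular. This applies in particular to the adjacency matrix and the Laplacian, also after adding an independent stationary potential.
\end{coro}

\noindent\textbf{Remarks.} (a) The hypothesis in Corollary \ref{cor-examples}(b) holds, for instance, for $d=2$ and for $d\geq11$ \cite{Gri,FH}.

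(b) Unimodularity cannot be dropped from Theorem \ref{thm-graphs}. The half-line is pinched, and its adjacency matrix has absolutely continuous spectrum of multiplicity one.

(c) In Theorem \ref{thm-graphs}(a) one cannot replace ``pinched'' by ``one-ended and finitely ramified''. Let $\xi$ be a Haar distributed $2$-adic integer and let $v(n)$ be the valuation of $n+\xi$. Join each $n\in\Z$ to that one of $n\pm2^{v(n)}$ which has valuation $v(n)+1$. This gives a one-ended tree in which $n$ and its descendants fill the interval $|j-n|<2^{v(n)}$. Put this tree on $\Z\times\{0\}$, put the usual line on each of $\Z\times\{\pm1\}$, and join $(n,0)$ to $(n,\pm1)$. The resulting graph is unimodular, one-ended and finitely ramified with $k=5$. On functions that are odd in the second coordinate, its adjacency matrix acts as that of $\Z$.

\section{A general inequality for simple absolutely continuous spectrum}\label{general}

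This section is deterministic. Let $(X,m)$ be a $\sigma$-finite measure space with separable $L^2(X,m)$. Let $L$ be a real selfadjoint operator on $L^2(X,m)$ with spectral projections $P(\cdot)$, whose absolutely continuous parts are $P_{ac}(\cdot)$. A measurable set $T$ is called \textit{small} if $1_TP(J)1_T$ is of trace class for every bounded interval $J$. We assume that $X$ is an increasing union of small sets $X_j$.

For a small set $T$ there are real, nonnegative trace class operators $R_T(\lambda)$ on $L^2(T)$ with
$$1_TP_{ac}(J)1_T=\int_JR_T(\lambda)\,d\lambda,\qquad \mult(\lambda)=\sup_j\rank R_{X_j}(\lambda)$$
(see the appendix). If $\mult(\lambda)=1$, there is a real function $\psi_\lambda$ on $X$, unique up to sign, such that $R_T(\lambda)=\langle1_T\psi_\lambda,\cdot\,\rangle1_T\psi_\lambda$. It spans the fiber at $\lambda$. If $\mult(\lambda)\neq1$ we put $\psi_\lambda=0$. The only part of the Plancherel formula that we need is
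\begin{equation}\label{bessel}
\int_\R|\langle\psi_\lambda,f\rangle|^2\,d\lambda\leq\|f\|^2,\qquad f\in L^2(T).
\end{equation}

Set $\rho(x,\lambda)=\psi_\lambda(x)^2$ and $d\nu=\rho\,dm\,d\lambda$. Thus $\nu=0$ if and only if $\mult\neq1$ almost everywhere. We measure the regularity of $\rho$ in $\lambda$ by
\begin{align*}
\alpha(T,J,\eta)&=\sup\{\nu(T\times S):S\subset J,\ |S|\leq\eta\},\\
\beta(T,J,\eta)&=\sup_{|s|\leq\eta}\int_J\int_T|\rho(x,\lambda+s)-\rho(x,\lambda)|\,dm(x)\,d\lambda .
\end{align*}
Both quantities are increasing in all three arguments and subadditive in $T$. For small $T$ and bounded $J$ they tend to $0$ as $\eta\to0$, because $\rho$ is integrable over $T$ times any bounded interval.

\begin{definition}
A small set $T$ has \emph{$k$ gates} if there are a real selfadjoint operator $A$ on $L^2(T)$ with compact resolvent, and real linear functionals $\ell_1,\dots,\ell_k$ on $D(A)$ that are continuous in the graph norm, with the following property. If $g\in D(A)$ and $\ell_1(g)=\dots=\ell_k(g)=0$, then the extension of $g$ by zero lies in $D(L)$ and $Lg=Ag$.
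\end{definition}

One should think of $A$ as the Dirichlet restriction of $L$ to $T$, and of the $\ell_a$ as normal derivatives at $k$ boundary points.

\begin{theorem}\label{thm-general}
For all $k\in\N$ and $\eps\in(0,1)$ there is a constant $C(k,\eps)$ with the following property. Let $T$ have $k$ gates and let $J$ be a compact interval of positive length. Suppose that $A$ has at most $n$ eigenvalues in $3J$, counted with multiplicity, where $n\geq1$. Then
$$\nu(T\times J)\leq 2k(\eps n+1)+\alpha\big(T,J,\eps|J|\big)+C(k,\eps)\,\beta\Big(T,J,\frac{|J|}{\eps n}\Big).$$
\end{theorem}

\noindent\textbf{Remark.} Unless it concentrates on a small set of energies, simple absolutely continuous spectrum can therefore carry mass of order $n$ on $T$ only by oscillating on the scale of the eigenvalue spacing. This is what happens on the half-line, where $\psi_\lambda(x)$ is a multiple of $\sin(\vartheta x)$ for $\lambda=2\cos\vartheta$.

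\medskip

The proof needs two lemmas. The first describes the generalized eigenfunctions on $T$. Let $(\phi_j)$ be an orthonormal basis of real eigenfunctions of $A$, with eigenvalues $E_j$. Put $c_j=(\ell_1(\phi_j),\dots,\ell_k(\phi_j))\in\R^k$. Continuity of the $\ell_a$ gives $\sum_j|c_j|^2/(1+E_j^2)<\infty$. Hence
$$U(z)b=\sum_j\frac{b\cdot c_j}{E_j-z}\,\phi_j,\qquad b\in\CC^k,$$
is a meromorphic family of maps from $\CC^k$ to $L^2(T)$. The dot denotes the bilinear product.

\begin{lemma}\label{lem-range}
For almost every $\lambda$, the range of $R_T(\lambda)$ is contained in $U(\lambda)\CC^k$. In particular, if $X$ is an increasing union of sets with $k$ gates, then $\mult\leq k$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the common kernel of the $\ell_a$. For $g\in\mathcal D$ and bounded $J$ we have
$$1_TP_{ac}(J)Ag=1_TP_{ac}(J)Lg=\int_J\lambda R_T(\lambda)g\,d\lambda .$$
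So $R_T(\lambda)(A-\lambda)g=0$ for almost every $\lambda$. Since $\mathcal D$ is separable in the graph norm, the exceptional set can be chosen independently of $g$.

Let $\lambda$ lie outside this set and differ from all $E_j$. Let $\varphi$ be in the range of $R_T(\lambda)$. Then the functional $g\mapsto\langle\varphi,(A-\lambda)g\rangle$ vanishes on $\mathcal D$; that is, $\varphi$ is a $\mathcal D$-eigenfunction in the sense of \cite{LT}. This functional is therefore a linear combination of the $\ell_a$. Evaluating it at the $\phi_j$ shows that $\varphi\in U(\lambda)\CC^k$.
\end{proof}

The second lemma is the main step. It says that if real functions are taken from an analytic family of $k$-dimensional spaces, and their modulus is nearly independent of the parameter, then they nearly lie in one fixed $k$-dimensional space.

\begin{lemma}\label{lem-rigid}
For all $k\in\N$ and $B\geq1$ there is $\delta>0$ such that the following holds on every $\sigma$-finite measure space $(T,m)$. Let $F(z):\CC^k\to L^2(T)$ be holomorphic in $|z|<2$. Assume that $F(z)$ is real for real $z$, that $\|F(z)\|\leq B$, and that $F(i)$ is an isometry. Let $\varphi_\lambda\in F(\lambda)\R^k$ be measurable in $\lambda\in[-1,1]$. Assume that
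$$\int_{-1}^1\|\varphi_\lambda^2-r\|_{L^1(T)}\,d\lambda\leq\delta$$
for some function $r\geq0$ with $\int r\,dm=1$. Then there is a subspace $W\subset L^2(T)$ of dimension at most $k$ such that
$$\int_{-1}^1\dist(\varphi_\lambda,W)^2\,d\lambda\leq1 .$$
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $(T_n,m_n,F_n,\varphi_n,r_n)$ with $\delta=\delta_n\to0$. Write $\varphi_{n,\lambda}=F_n(\lambda)b_n(\lambda)$ with $b_n(\lambda)\in\R^k$. After passing to a subsequence,
\begin{equation}\label{flat}
\|\varphi_{n,\lambda}^2-r_n\|_{L^1}\to0\quad\text{for almost every }\lambda\in[-1,1].
\end{equation}

We first move all of these data to one compact space. Let $\mathcal A$ be the real Hilbert space of power series $f(z)=\sum_ja_jz^j$ with $a_j\in\R^k$ and $\|f\|^2=\sum_j4^j|a_j|^2<\infty$. Parseval's identity for the Taylor series of $F_n$ gives a measurable map $x\mapsto f_x$ from $T_n$ to $\mathcal A$ with
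$$(F_n(z)b)(x)=f_x(z)\cdot b,\qquad\int\|f_x\|^2\,dm_n(x)\leq kB^2 .$$
Put $s_x=\sqrt{r_n(x)}$ and $t_x=(\|f_x\|^2+s_x^2)^{1/2}$. Let $\pi_n$ be the image of the measure $t_x^2\,dm_n(x)$ under $x\mapsto(f_x,s_x)/t_x$. If $\Phi\geq0$ is measurable and positively homogeneous of degree two, then
$$\int\Phi(f_x,s_x)\,dm_n(x)=\int\Phi\,d\pi_n .$$
The measures $\pi_n$ have mass at most $kB^2+1$. They live on the closed unit ball of $\mathcal A\oplus\R$, which is compact and metrizable in the weak topology. The evaluations $f\mapsto f(z)$, $|z|<2$, are continuous on this ball. Passing to a further subsequence, we may assume that $\pi_n$ converges weakly to a measure $\pi$. Let $\mathcal S$ be its support.

Since $F_n(i)$ is an isometry, $\int|f(i)\cdot b|^2d\pi=|b|^2$ for all $b\in\CC^k$. Hence there are $(f_1,s_1),\dots,(f_k,s_k)\in\mathcal S$ for which
$$\Delta(z)=\det(f_1(z),\dots,f_k(z))$$
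does not vanish at $z=i$. The set $\Omega=\{|z|<2:\Delta(z)\neq0\}$ is connected and contains all but finitely many points of $[-1,1]$. For $\sigma\in\{-1,1\}^k$ and $z\in\Omega$, let $b^\sigma(z)$ be the solution of
$$f_a(z)\cdot b=\sigma_as_a,\qquad a=1,\dots,k .$$
It is holomorphic on $\Omega$. Call $\sigma$ \textit{persistent} if $(f(z)\cdot b^\sigma(z))^2=s^2$ for all $z\in\Omega$ and all $(f,s)\in\mathcal S$.

\medskip

\textit{Claim 1.} For almost every $\lambda\in[-1,1]$ the sequence $b_n(\lambda)$ is bounded, and each of its limit points equals $b^\sigma(\lambda)$ for a persistent $\sigma$.

Proof of the claim. Let $\lambda\in\Omega$ satisfy \eqref{flat}. The quadratic form $b\mapsto\int(f(\lambda)\cdot b)^2d\pi$ on $\R^k$ is positive definite, because $\Delta(\lambda)\neq0$ and the $(f_a,s_a)$ lie in $\mathcal S$. It is the limit of the forms $b\mapsto\|F_n(\lambda)b\|^2$. As $\|\varphi_{n,\lambda}\|^2\to1$, the sequence $b_n(\lambda)$ is bounded.

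If $b$ is a limit point, then \eqref{flat} gives $\int|(f(\lambda)\cdot b)^2-s^2|\,d\pi=0$. By continuity,
\begin{equation}\label{square}
(f(\lambda)\cdot b)^2=s^2\quad\text{for all }(f,s)\in\mathcal S .
\end{equation}
Applying this to the $(f_a,s_a)$ shows that $b=b^\sigma(\lambda)$ for some $\sigma$. If $\sigma$ is not persistent, then for some $(f,s)\in\mathcal S$ the holomorphic function $(f\cdot b^\sigma)^2-s^2$ is not identically zero on $\Omega$. Then \eqref{square} holds with $b=b^\sigma(\lambda)$ for only countably many $\lambda$. This proves the claim.

\medskip

Fix $\lambda_0\in\Omega\cap[-1,1]$ and put $W_n=F_n(\lambda_0)\CC^k$.

\medskip

\textit{Claim 2.} For almost every $\lambda\in[-1,1]$ we have $\dist(\varphi_{n,\lambda},W_n)\to0$.

Proof of the claim. Let $\sigma$ be persistent and $(f,s)\in\mathcal S$. The holomorphic function $f\cdot b^\sigma$ takes only the values $\pm s$ on the connected set $\Omega$, so it is constant. Thus, along any subsequence with $b_n(\lambda)\to b^\sigma(\lambda)$,
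$$\|\varphi_{n,\lambda}-F_n(\lambda_0)b^\sigma(\lambda_0)\|^2\longrightarrow\int\big(f(\lambda)\cdot b^\sigma(\lambda)-f(\lambda_0)\cdot b^\sigma(\lambda_0)\big)^2d\pi=0 .$$
By Claim 1, every subsequence has a further subsequence of this kind. This proves the claim.

\medskip

Finally, $\dist(\varphi_{n,\lambda},W_n)^2\leq\|\varphi_{n,\lambda}\|^2\leq1+\|\varphi_{n,\lambda}^2-r_n\|_{L^1}$. Therefore
$$\int_{-1}^1\dist(\varphi_{n,\lambda},W_n)^2d\lambda\leq\int_{-1}^1\min\{1,\dist(\varphi_{n,\lambda},W_n)^2\}\,d\lambda+\delta_n .$$
The right side tends to $0$ by Claim 2. This contradicts the choice of the counterexamples.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}]
Divide $J$ into $M=\lceil\eps n\rceil$ intervals of equal length $\eta\leq|J|/(\eps n)$. Put $\kappa=\lceil4/\eps^2\rceil$. Call one of these intervals $I$ \textit{crowded} if $3I$ contains more than $\kappa$ eigenvalues of $A$. Each eigenvalue lies in at most four of the intervals $3I$. So the crowded intervals have total length at most $4n\eta/\kappa\leq\eps|J|$, and they contribute at most $\alpha(T,J,\eps|J|)$ to $\nu(T\times J)$.

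For each interval $I$ of the subdivision put
$$\bar\rho_I=\frac1\eta\int_I\rho(\cdot,\lambda)\,d\lambda,\qquad\osc(I)=\int_I\|\rho(\cdot,\lambda)-\bar\rho_I\|_{L^1(T)}\,d\lambda .$$
Then
$$\sum_I\osc(I)\leq\frac1\eta\int_{-\eta}^\eta\int_J\|\rho(\cdot,\lambda+s)-\rho(\cdot,\lambda)\|_{L^1(T)}\,d\lambda\,ds\leq2\beta(T,J,\eta).$$
Let $\delta$ be the smallest of the constants in Lemma \ref{lem-rigid} for the dimensions $1,\dots,k$ and $B=4\cdot5^\kappa$. The theorem follows, with $C(k,\eps)=4/\delta$, once we show that
\begin{equation}\label{window}
\nu(T\times I)\leq2k+\frac2\delta\,\osc(I)\qquad\text{if $I$ is not crowded.}
\end{equation}

Put $a=\nu(T\times I)$. We may assume that $a>0$ and $\osc(I)\leq\delta a/2$. Let $\theta$ be the increasing affine map of $[-1,1]$ onto $I$, and let $e_j=\theta^{-1}(E_j)$. Define
$$q(z)=\prod_{|e_j|\leq3}(e_j-z),\qquad F(z)b=\sum_j\frac{q(z)}{e_j-z}\,(b\cdot c_j)\,\phi_j .$$
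The product has at most $\kappa$ factors, and $F$ is holomorphic in $|z|<2$. For such $z$ we have $|e_j-z|\leq5|e_j-i|$ if $|e_j|\leq3$, and $|e_j-i|\leq4|e_j-z|$ if $|e_j|>3$. Comparing the terms in
$$\|F(z)b\|^2=\sum_j\Big|\frac{q(z)}{e_j-z}\Big|^2|b\cdot c_j|^2$$
gives $\|F(z)b\|\leq B\|F(i)b\|$ for all $b\in\CC^k$. The Hermitian form $\|F(i)b\|^2$ has a real matrix, and $F$ vanishes identically on its kernel. We discard the kernel and make a real change of basis. Then $F(i)$ is an isometry on $\CC^{k'}$ for some $k'\leq k$, and $\|F(z)\|\leq B$.

Now put
$$\varphi_\lambda=\sqrt{\eta/a}\;1_T\psi_{\theta(\lambda)},\qquad r=(\eta/a)\,\bar\rho_I .$$
By Lemma \ref{lem-range}, and because $\psi$ is real, $\varphi_\lambda\in F(\lambda)\R^{k'}$ for almost every $\lambda$. In particular $k'\geq1$. Moreover,
$$\int_Tr\,dm=1,\qquad\int_{-1}^1\|\varphi_\lambda\|^2d\lambda=2,\qquad\int_{-1}^1\|\varphi_\lambda^2-r\|_{L^1}d\lambda=\frac2a\osc(I)\leq\delta .$$
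By Lemma \ref{lem-rigid}, some subspace $W$ of dimension at most $k$ carries at least half of the integral of $\|\varphi_\lambda\|^2$. Let $(w_l)$ be an orthonormal basis of $W$. Then \eqref{bessel} gives
$$\frac a2\leq\sum_l\int_I|\langle\psi_\lambda,w_l\rangle|^2d\lambda\leq k .$$
This proves \eqref{window} and the theorem.
\end{proof}

\section{Self-similar metric measure spaces}\label{fractals}

We use the standard theory in \cite{Kig}. Let $K=\bigcup_{i=1}^NF_i(K)$, $N\geq2$, be a connected p.c.f.\ self-similar set with finite boundary $V_0$. For a word $w=w_1\dots w_l$ put $F_w=F_{w_1}\circ\dots\circ F_{w_l}$, and call $K_w=F_w(K)$ a cell of level $l$. Distinct cells of the same level meet only in the images of $V_0$.

Fix a regular harmonic structure with weights $r_i\in(0,1)$, and let $(\ee,\ff)$ be its energy form. A continuous function $u$ belongs to $\ff$ if and only if all $u\circ F_i$ do, and then
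\begin{equation}\label{selfsim}
\ee(u,u)=\sum_ir_i^{-1}\ee(u\circ F_i,u\circ F_i).
\end{equation}
Fix also a self-similar probability measure $m$ with weights $\mu_i>0$. Put $\tau_i=r_i\mu_i$, and define $\gamma$ by $\sum_i\tau_i^\gamma=1$. Then $\gamma<1$, and $2\gamma$ is the spectral dimension. By \cite{KL}, the Dirichlet and the Neumann Laplacian on $K$ have $O(t^\gamma)$ eigenvalues below $t$ as $t\to\infty$. For a word $w$ we write $r_w$, $\mu_w$, $\tau_w$ for the products of the weights of its letters.

For $\omega\in\{1,\dots,N\}^\N$ the \textit{blow-up} $X^\omega=\bigcup_nX_n$ is defined as in \cite{Sab04}. Each $X_n$ is a copy of $K$, and $X_{n-1}$ is embedded in $X_n$ by $F_{\omega_n}$. We identify $X_0$ with $K$. On $X_n$ we use the measure $\mu_{\omega_1\dots\omega_n}^{-1}m$ and the energy $r_{\omega_1\dots\omega_n}\ee$. The measures are consistent and define $m^\omega$. The energies increase with $n$ to a closed form $\ee^\omega$. Its domain $\ff^\omega$ consists of the $u\in L^2(X^\omega,m^\omega)$ that belong to $\ff$ on every $X_n$ and have finite total energy. Let $L^\omega$ be the associated nonnegative operator.

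Let $\PP$ be the product measure under which each letter of $\omega$ equals $i$ with probability $\tau_i^\gamma$. In the setting of \cite{Sab03,Sab04} all $\tau_i$ are equal, and $\PP$ is the uniform measure used there.

\begin{definition}
A \emph{dead end} of $K$ is a nonempty union $D$ of cells of one level that has at most one point in common with the union of $V_0$ and the remaining cells of that level.
\end{definition}

\begin{theorem}\label{thm-fractals}
For every regular harmonic structure and every self-similar measure on $K$, the following holds for $\PP$-almost every $\omega$.
\begin{itemize}
\item[(a)] The operator $L^\omega$ satisfies $\mult(\lambda)\neq1$ for almost every $\lambda$.
\item[(b)] If $K$ has a dead end, then $L^\omega$ has purely singular spectrum.
\end{itemize}
\end{theorem}

\begin{proof}
We attach a superscript $\omega$ to the objects of Section \ref{general}. They depend measurably on $\omega$. Indeed, the resolvent of $L^\omega$ is the limit of the Neumann resolvents of the $X_n$, and the $n$-th of these depends on $n$ letters only; see the appendix.

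\medskip

\textit{Claim 1.} Each $X_n$ is small, and $\nu^\omega(X_0\times[0,t])$ is bounded uniformly in $\omega$ for each $t$. Let $T$ be a union of cells of one level in $X_n$. Let $\Gamma$ be the set of points where $T$ meets the remaining cells of that level or the boundary of $X_n$. Then $T$ has $|\Gamma|$ gates, and $A$ is the Laplacian on $T$ with Dirichlet condition on $\Gamma$.

Proof of the claim. Let $L_n$ be the Neumann Laplacian of $X_n$. Dropping the energy and the mass outside $X_n$ in the variational formula for the resolvent gives
$$1_{X_n}(L^\omega+1)^{-1}1_{X_n}\leq(L_n+1)^{-1}.$$
The right side is of trace class because $\gamma<1$, and $L_0$ does not depend on $\omega$. This proves the first sentence.

Let $A$ be the operator on $L^2(T)$ defined by $\ee^\omega$ on the functions that vanish on $\Gamma$ and outside $T$. It has compact resolvent. For $g\in D(A)$ consider the functional
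$$u\mapsto\ee^\omega(u,g)-\langle u,Ag\rangle,\qquad u\in\ff^\omega .$$
If $u$ vanishes on $\Gamma$, then by \eqref{selfsim} the function $1_Tu$ lies in the form domain of $A$ and $\ee^\omega(u,g)=\ee^\omega(1_Tu,g)$. So the functional vanishes on such $u$. These $u$ form a subspace of codimension at most $|\Gamma|$. Choose real functions $u_1,\dots,u_{|\Gamma|}$ that span a complement, and put $\ell_a(g)=\ee^\omega(u_a,g)-\langle u_a,Ag\rangle$. The $\ell_a$ are continuous in the graph norm. If they all vanish at $g$, then $g\in D(L^\omega)$ and $L^\omega g=Ag$. This proves the claim.

\medskip

For $w=w_1\dots w_l$ let $\bar w\omega=(w_l,\dots,w_1,\omega_1,\omega_2,\dots)$. There is a natural identification of $X^{\bar w\omega}$ with $X^\omega$. It takes the base copy $X_0$ of the former to the cell $K_w$ of the latter. The measures differ by a constant factor, and $L^{\bar w\omega}=\tau_wL^\omega$. Consequently,
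\begin{equation}\label{scaling}
\begin{aligned}
\nu^\omega(K_w\times S)&=\nu^{\bar w\omega}(X_0\times\tau_wS),\\
\alpha^\omega(K_w,J,\eta)&=\alpha^{\bar w\omega}(X_0,\tau_wJ,\tau_w\eta),\\
\beta^\omega(K_w,J,\eta)&=\beta^{\bar w\omega}(X_0,\tau_wJ,\t\tau_w\eta).
\end{aligned}
\end{equation}
Put $\tau_*=\min_i\tau_i$. For $\Lambda>1$ let $\mathcal W$ be the finite set of words with $\tau_*<\Lambda\tau_w\leq1$.

\medskip

\textit{Claim 2.} There is a constant $C_0$, independent of $\Lambda$, with the following two properties. The cells $K_w$, $w\in\mathcal W$, cover $K$, and almost every point lies in at most $C_0$ of them. For every measurable $\Phi\geq0$,
$$\Lambda^\gamma\,\EE\,\Phi(\omega)\leq\sum_{w\in\mathcal W}\EE\,\Phi(\bar w\omega)\leq C_0\Lambda^\gamma\,\EE\,\Phi(\omega).$$

Proof of the claim. Every infinite word has at least one initial segment in $\mathcal W$, and at most $1+\log\tau_*/\log\max_i\tau_i$ of them. This gives the covering property. The set $\mathcal W$ is invariant under reversal of words, so the cylinders $[\bar w]$, $w\in\mathcal W$, cover the sequence space with the same bounds. Since $\EE\,\Phi(\bar w\omega)=\tau_w^{-\gamma}\,\EE(\Phi1_{[\bar w]})$ and $\Lambda^\gamma\leq\tau_w^{-\gamma}\leq\tau_*^{-\gamma}\Lambda^\gamma$, the claim follows.

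\medskip

We now prove (a). Fix $t>0$ and $\eps\in(0,1)$. Apply Theorem \ref{thm-general} to $T=X_0$ and $J=[0,t\Lambda]$, with $k=|V_0|$. Here $A$ is the Dirichlet Laplacian on $K$, so we may take $n=C_1\Lambda^\gamma$, where $C_1\geq1$ depends on $t$ but not on $\Lambda$.

For $w\in\mathcal W$ we have $[0,\tau_*t]\subset\tau_wJ\subset[0,t]$. We split all terms of the inequality over the cells $K_w$, $w\in\mathcal W$, use \eqref{scaling}, and take expectations. Claim 2 gives
\begin{align*}
C_0^{-1}\Lambda^\gamma\,\EE\,\nu^\omega(X_0\times[0,\tau_*t])
&\leq\EE\,\nu^\omega(X_0\times J)\\
&\leq2k(\eps C_1\Lambda^\gamma+1)+C_0\Lambda^\gamma\,\EE\,\alpha^\omega(X_0,[0,t],\eps t)\\
&\qquad+C(k,\eps)\,C_0\Lambda^\gamma\,\EE\,\beta^\omega\Big(X_0,[0,t],\frac t{\eps C_1\Lambda^\gamma}\Big).
\end{align*}
Divide by $\Lambda^\gamma$. Let first $\Lambda\to\infty$ and then $\eps\to0$. By Claim 1 and dominated convergence, the right side tends to $0$. As $t$ is arbitrary and $L^\omega\geq0$, we get $\nu^\omega(X_0\times\R)=0$ almost surely.

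By scaling, $\nu^\omega(X_n\times\R)=0$ if and only if the same holds for $X_0$ and the sequence $(\omega_{n+1},\omega_{n+2},\dots)$. Since $\PP$ is shift invariant, $\nu^\omega=0$ almost surely. This proves (a).

For (b), let $D$ be a dead end of level $l$ and choose a cell $K_w\subset D$ of that level. Almost surely $\omega_n\omega_{n-1}\dots\omega_{n-l+1}=w$ for infinitely many $n$. For such $n$ the copy of $D$ in $X_n$ contains $X_{n-l}$, and by Claim 1 it has one gate. Thus $X^\omega$ is an increasing union of sets with one gate, and Lemma \ref{lem-range} gives $\mult\leq1$. Together with (a) this gives $\mult=0$ almost everywhere.
\end{proof}

Recall that $K$ is a \textit{dendrite} if it contains no simple closed curve. The Vicsek sets and Hata's tree-like set are examples.

\begin{coro}\label{cor-dendrites}
Let $K$ be a p.c.f.\ self-similar dendrite that is not homeomorphic to an interval. Then for every regular harmonic structure and every self-similar measure, $L^\omega$ has purely singular spectrum for $\PP$-almost every $\omega$.
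\end{coro}

\begin{proof}
For each level $l$ form the bipartite incidence graph of the cells of level $l$ and the points that lie in at least two of them. The cells are arcwise connected and meet in finite sets, so a cycle in this graph would give a simple closed curve in $K$. Hence the graph is a tree. Its leaves are cells that meet the other cells in one point.

Suppose that $K$ has no dead end. Then every leaf, at every level, meets $V_0$. Let $Y$ be the union of the arcs between points of $V_0$. Every cell is a leaf or separates two leaves, so every cell meets $Y$. Since the cells shrink to points, $K=Y$ is a finite topological tree. It contains arbitrarily many disjoint copies of itself, so it has no branch point. Thus $K$ is an arc, contrary to the assumption. Now apply Theorem \ref{thm-fractals}(b).
\end{proof}

\noindent\textbf{Remark.} The interval has to be excluded, since its standard Laplacian blows up almost surely to $-d^2/dx^2$ on $\R$. That operator has multiplicity two, in agreement with Theorem \ref{thm-fractals}(a).

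\section{Back to graphs: proof of Theorem \ref{thm-graphs} and its corollaries}\label{back}

We apply Section \ref{general} with $X=V$ and the counting measure. A finite set $T$ has $|\partial T|$ gates. Indeed, take for $A$ the restriction of $h$ to $T\times T$, and use the functionals
$$g\mapsto\sum_{x\in T}h(y,x)g(x),\qquad y\in\partial T .$$
The operator $A$ has $|T|$ eigenvalues. By \eqref{bessel}, $\nu(\{x\}\times\R)\leq1$ for every vertex $x$. The function $\rho$ depends measurably on $(G,h)$ and is invariant under isomorphisms.

\begin{proof}[Proof of Theorem \ref{thm-graphs}]
We begin with (b). Fix a compact interval $J$ and $\eps\in(0,1)$. For any function $\Phi\geq0$ of the marked graph and a vertex, invariant under isomorphisms, the mass transport principle gives
$$\EE\,\Phi(o)=\EE\Big[\frac1{|T_j(o)|}\sum_{x\in T_j(o)}\Phi(x)\Big].$$
On the event $|\partial T_j(o)|\leq k$ we apply Theorem \ref{thm-general} with $T=T_j(o)$ and $n=|T|$, use the subadditivity of $\alpha$ and $\beta$, and divide by $|T|$. On the complementary event we use $\nu(T\times J)\leq|T|$. Taking expectations, we obtain
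\begin{align*}
\EE\,\nu(\{o\}\times J)&\leq\PP(|\partial T_j(o)|>k)+2k\eps+\EE\frac{2k}{|T_j(o)|}+\EE\,\alpha(\{o\},J,\eps|J|)\\
&\qquad+C(k,\eps)\,\EE\,\beta\Big(\{o\},J,\frac{|J|}{\eps|T_j(o)|}\Big).
\end{align*}
Here $\alpha\leq1$ and $\beta\leq2$. Let first $j\to\infty$ and then $\eps\to0$. By bounded convergence, $\nu(\{o\}\times J)=0$ almost surely. By unimodularity the same then holds at every vertex. So $\nu=0$, which proves (b).

For (a) we construct the partitions. Let $\mathcal T$ be the family of all finite connected components of the graphs $G-y$, $y\in V$. Every member has exactly one boundary vertex.

Two members $T$ and $T'$ that intersect are nested. To see this, let $\partial T=\{y\}$ and $\partial T'=\{y'\}$. If $y'\notin T$, then $T$ is connected in $G-y'$, so $T\subset T'$. Likewise, $y\notin T'$ implies $T'\subset T$. In the remaining case the finite set $T\cup T'$ has empty boundary, which is impossible.

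Let $T_j(x)$ be the largest member of $\mathcal T$ that contains $x$ and has at most $j$ elements. Put $T_j(x)=\{x\}$ if there is no such member. By the nesting property these sets form a partition, and it is determined by $G$. Since $G$ is pinched, $o$ lies in arbitrarily large members of $\mathcal T$. Hence $|T_j(o)|\to\infty$, and $|\partial T_j(o)|=1$ for large $j$. So (b) applies and gives $\mult\neq1$.

On the other hand, $V$ is an increasing union of sets with one gate, so $\mult\leq1$ by Lemma \ref{lem-range}. Thus $\mult=0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-trees}]
That (i) implies (ii) is Theorem \ref{thm-graphs}(a). Suppose that $G$ has at least two ends with positive probability. By a result of Bordenave, Sen and Vir\'ag \cite{BSV}, it carries an invariant line ensemble of positive density. This is a jointly unimodular family of vertex-disjoint, bi-infinite paths that contains the root with positive probability. Let $h$ be the adjacency matrix of this family. Then, with positive probability, the adjacency matrix of $\Z$ is a direct summand of $L$. So (ii) fails.
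\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-examples}]
The tree in (a) is unimodular, and it has one end almost surely by \cite{BLPS}. So Theorem \ref{thm-graphs}(a) applies.

For (b) we use standard facts on percolation from \cite{Gri}, including that $\chi(p)<\infty$ for $p<p_c$ and $\chi(p)\to\infty$ as $p\uparrow p_c$. Let $Q$ be a limit point of the $Q_p$. The law $Q_p$ is $P_p$ biased by the size of the cluster of the origin. This size does not change under rerooting, so the rooted cluster is unimodular under $Q_p$, and hence under $Q$. Put $B_r=[-r,r]^d\cap\Z^d$. Since $Q_p(0\not\leftrightarrow B_r^c)\leq|B_r|/\chi(p)$, the cluster is infinite $Q$-almost surely. It remains to show that it is pinched.

For $r<R$ let $D_{r,R}$ be the local event that there are two edge-disjoint open paths from $B_r$ to $B_R^c$. We stop these paths when they first leave $B_R$. Suppose that $D_{r,R}$ occurs and that $0\leftrightarrow x$, where $x\notin B_{R+1}$. Follow an open path from $x$ to $0$ until it first meets $B_r$ or one of the two paths. In the second case, continue along the path that was met, back to $B_r$. This shows that the events $\{B_r\leftrightarrow x\}$ and $\{B_r\leftrightarrow B_R^c\}$ occur disjointly. By the van den Berg--Kesten inequality and summation over $x$,
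$$Q_p(D_{r,R})\leq\frac{|B_{R+1}|}{\chi(p)}+|B_r|\,P_{p_c}(B_r\leftrightarrow B_R^c).$$
Hence $Q(D_{r,R})\leq|B_r|\,P_{p_c}(B_r\leftrightarrow B_R^c)$. This tends to $0$ as $R\to\infty$, because $P_{p_c}$ has no infinite cluster.

So, $Q$-almost surely, for every $r$ there is $R$ such that $D_{r,R}$ fails. By Menger's theorem, a single edge then separates $B_r$ from $B_R^c$ in the open subgraph. Removing this edge splits the cluster into two components. One of them is finite, contains all vertices of the cluster in $B_r$, and has one boundary vertex. Thus the cluster is pinched.
\end{proof}

\appendix

\section{Spectral densities and multiplicity}

We keep the notation of Section \ref{general}. Let
$$\mathcal U:\operatorname{Ran}P_{ac}(\R)\longrightarrow\int_\R^\oplus\hil_\lambda\,d\lambda$$
be a unitary map that turns $L$ into multiplication by $\lambda$. It may be taken to be the absolutely continuous part of the expansion in \cite{LT}, normalized with respect to Lebesgue measure. By definition $\mult(\lambda)=\dim\hil_\lambda$.

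If $T$ is small and $J$ is bounded, then $\mathcal UP_{ac}(J)1_T$ is a Hilbert--Schmidt operator. Hence there is a measurable family of Hilbert--Schmidt operators $\mathcal U_T(\lambda):L^2(T)\to\hil_\lambda$ with
$$(\mathcal UP_{ac}(\R)f)(\lambda)=\mathcal U_T(\lambda)f,\qquad f\in L^2(T).$$
The operators $R_T(\lambda)=\mathcal U_T(\lambda)^*\mathcal U_T(\lambda)$ are the densities used in Section \ref{general}. They are compatible with restriction to smaller sets. The union of the spaces $L^2(X_j)$ is dense, so for almost every $\lambda$ the union of the ranges of the $\mathcal U_{X_j}(\lambda)$ is dense in $\hil_\lambda$. This gives $\mult(\lambda)=\sup_j\rank R_{X_j}(\lambda)$ for every exhaustion by small sets. Inequality \eqref{bessel} follows from
$$|\langle\psi_\lambda,f\rangle|^2\leq\langle f,R_T(\lambda)f\rangle,\qquad\int\langle f,R_T(\lambda)f\rangle\,d\lambda=\|P_{ac}(\R)f\|^2 .$$

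Finally, for $f,g\in L^2(T)$ and almost every $\lambda$,
$$\langle f,R_T(\lambda)g\rangle=\lim_{\eta\downarrow0}\frac1{2\pi i}\big\langle f,\big((L-\lambda-i\eta)^{-1}-(L-\lambda+i\eta)^{-1}\big)g\big\rangle .$$
So $R_T(\lambda)$ is real when $L$ is real. The formula also shows that if the resolvent of $L$ depends measurably on a parameter, then $R_T$, $\mult$ and $\rho$ have versions that are jointly measurable in $\lambda$ and that parameter.

\end{document}
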